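\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\gs}{\sigma}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Plov}{Plov}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}

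\title[Slow dynamics on rationally connected varieties]
{Polynomial growth of integrable maps on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a birational transformation of a complex projective manifold $X$ of dimension $d$. Assume that $f$ is integrable, meaning that it preserves a tower of fibrations and has bounded degree along each of them. We bound the degree growth of $f$ in terms of the maximal rationally connected fibration of $X$.
If $X$ is rationally connected and $f$ is an automorphism, the Jordan blocks of $f^*$ on $H^{1,1}(X)$ have size at most $193$, independently of $d$. The polynomial log-volume growth of $f$ and the GK-dimension of its twisted homogeneous coordinate rings are then at most linear in $d$.
If $X$ is rationally connected and $f$ is only birational, we prove $\deg(f^n)=O(n^{d+6})$. The exponent $d+6$ is attained on $\P^d$ for every $d\ge 10$.
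\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Zero entropy transformations}

Let $X$ be a complex projective manifold of dimension $d\ge1$ with an ample class $H$. For $f\in\Bir(X)$, put $\deg(f^n)=((f^n)^*H\cdot H^{d-1})$. We say that $f$ has \emph{zero entropy} if this sequence grows subexponentially. If $f$ is moreover an automorphism, then $\deg(f^n)\asymp n^{k(f)}$, where $k(f)+1$ is the size of the largest Jordan block of $f^*$ on $H^{1,1}(X)$. The following general bounds are known.

\begin{thm}[\cite{DLOZ,LOZ,Hu}]\label{known}
If $f\in\Bir(X)$ has zero entropy, then $\deg(f^n)=O(n^{2d-2})$. If $f\in\Aut(X)$, then $k(f)$ is even and $k(f)\le 2(d-\kappa(X))$.
\end{thm}

The exponent $2d-2$ is due to Dinh--Lin--Oguiso--Zhang for automorphisms and to Hu for birational maps; see also \cite{HJ2}. The bound involving the Kodaira dimension is due to Lin--Oguiso--Zhang.

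Powers of an elliptic curve show that $2d-2$ is optimal. It does not follow that it is optimal for Cremona transformations, or on rationally connected varieties, where $\kappa(X)$ gives no information. Silverman \cite[Conjecture 2]{Si} predicted that on $\P^d$ the exponent is an integer at most $d$. Cantat observed that a rational threefold of Oguiso--Truong \cite{OT} gives the exponent $4$; see \cite[Example 1.11]{Ur}. This leaves open whether the right answer for $\P^d$ is close to $d$ or to $2d$.

\subsection{Integrable maps}

We settle this for the following class of maps.

\begin{defn}\label{def-tower}
A \emph{tower of type $(r_1,\dots,r_s)\in\Z_{\ge0}^s$} for $f\in\Bir(X)$ is a sequence of dominant rational maps with irreducible general fibers
$$X=X_s\dto X_{s-1}\dto\cdots\dto X_0=\{\mathrm{pt}\}$$
such that some positive power of $f$ descends to $f_i\in\Bir(X_i)$ for every $i$, and the degree of $f_i^n$ along the general fibers of $X_i\dto X_{i-1}$ is $O(n^{r_i})$. We call $f$ \emph{integrable} if it has a tower of type $(0,\dots,0)$.
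\end{defn}

A map with such a tower has zero entropy, by the product formula of Dinh--Nguy\^en \cite{DN}. The relative degree along a curve fibration is always bounded, so any map preserving a full flag of fibrations is integrable. So are all zero entropy maps of surfaces \cite{DF}, all zero entropy automorphisms of abelian varieties, and the maps they induce on finite quotients. We do not require first integrals or a symplectic form.

Let $z=z(X)$ be the dimension of the base of the maximal rationally connected (MRC) fibration of $X$. Thus $z=0$ if and only if $X$ is rationally connected, and $z=d$ if and only if $X$ is not uniruled. For integrable automorphisms, $d$ may be replaced by $z$ in Theorem~\ref{known}, up to an absolute constant.

\begin{thm}\label{thm-aut}
Let $f\in\Aut(X)$ be integrable. Then
$$k(f)\le\max\{192,\ 2z-2\}.$$
In particular, $k(f)\le192$ when $X$ is rationally connected, of any dimension.
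\end{thm}

We do not expect $192$ to be optimal. For birational maps we find the exact bound.

\begin{thm}\label{thm-bir}
Let $f\in\Bir(X)$ be integrable.
\begin{enumerate}
\item We have $\deg(f^n)=O\big(n^{d+\max\{6,\,z-2\}}\big)$. In particular, $\deg(f^n)=O(n^{d+6})$ when $X$ is rationally connected.
\item For every $d\ge10$, some integrable $f\in\Bir(\P^d)$ satisfies $\deg(f^n)\asymp n^{d+6}$. The bound in (1) is also attained for all $d\ge z\ge8$.
\end{enumerate}
\end{thm}

So for integrable Cremona transformations in dimension at least $10$, Silverman's bound is wrong by exactly $6$. Both theorems extend to towers of any type, with an additive error depending only on $\sum r_i$; see Theorem~\ref{thm-general}.

\subsection{Fiber powers of abelian varieties}

We show that each step of an integrable tower raises the exponent by at most $1$, except for the steps inside a single family of abelian varieties, which may raise it by $2$. A long Jordan chain in that family produces a high fiber power of one abelian variety. The next theorem says that a rationally connected variety cannot dominate such a fiber power.

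Let $K=\C(X)$ and let $B$ be an abelian variety of dimension $g\ge1$ over $K$. Let $M\subset\overline K$ be the algebraic closure of the field generated over $\C$ by the moduli point of $B$, for some polarization. We call $x_1,\dots,x_k\in B(K)$ \emph{independent} if $\trdeg_M M(x_1,\dots,x_k)=kg$.

\begin{thm}\label{thm-power}
Suppose that $B(K)$ contains $k$ independent points. Then
$$z(X)\ge kg+\trdeg_\C M$$
in each of the following cases.
\begin{enumerate}
\item $k\ge97$.
\item $M=\C$ and $k\ge6$.
\item $g=1$ and $k\ge10$.
\item $k\ge8$, and $B$ is the base change of a non-isotrivial elliptic curve over a subfield of $K$ of transcendence degree one over $\C$.
\end{enumerate}
\end{thm}

Case (2) is the Reid--Tai criterion, as applied to torus quotients by Koll\'ar--Larsen \cite{KL}. Case (3) is the classical fact that the cusp form of weight $12$ gives a holomorphic form on $\overline M_{1,11}$; it is the source of the constant $6$. For fiber powers of the universal abelian variety, the relation between cusp forms and pluricanonical forms was studied by Ma \cite{Ma}. We need the uniformity in (1), over all $g$ and all subvarieties of the moduli spaces. It rests on Zarhin's trick and on Shepherd-Barron's theorem \cite{SB}.

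\subsection{Gelfand--Kirillov dimension}

For a zero entropy automorphism $f$, the polynomial log-volume growth $\Plov(f)$ is the growth exponent of $\big(\sum_{i=0}^n(f^i)^*H\big)^d$ \cite{CP,LOZ}. By Keeler \cite{Ke} and Lin--Oguiso--Zhang \cite{LOZ}, the twisted homogeneous coordinate rings of $(X,f)$ have GK-dimension $\GK(X,f)=\Plov(f)+1$. Hu--Jiang \cite{HJ1} proved
$$\Plov(f)\le\big(k(f)/2+1\big)\,d.$$
This gives the optimal general bound $\Plov(f)\le d^2$ asked for in \cite{LOZ}. Combined with Theorem~\ref{thm-aut}, it gives the following.

\begin{cor}
Let $f\in\Aut(X)$ be integrable. Then $\Plov(f)\le\max\{97,z\}\cdot d$. If $X$ is rationally connected, then $\GK(X,f)\le97d+1$.
\end{cor}

\subsection{Two remaining questions}

We do not prove the integrality part of Silverman's conjecture, and we cannot remove the tower hypothesis. Non-integrable birational maps of zero entropy do exist: discrete Painlev\'e equations provide examples. We know of no such automorphism.

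\begin{question}
\begin{enumerate}
\item Is every zero entropy automorphism of a projective manifold integrable?
\item Is $\deg(f^n)=O(n^{d+c})$, with $c$ an absolute constant, for every $f\in\Bir(\P^d)$ of zero entropy?
\end{enumerate}
\end{question}

\subsection{Organization of the paper}

Section~\ref{sec-heights} bounds the growth along a fibration whose fibers have no holomorphic $1$-forms. Section~\ref{sec-alb} collects all the other fibrations into one Albanese variety. Section~\ref{sec-power} proves Theorem~\ref{thm-power} and involves no dynamics. The upper bounds are deduced in Section~\ref{sec-upper}, and the examples are given in Section~\ref{sec-ex}.

\subsection*{Notations and conventions}

All fields contain $\C$. We write $K=\C(X)$ and $\gs=f^*\in\Aut(K)$. A \emph{function field $L'/L$} is a finitely generated extension in which $L$ is algebraically closed. Its irregularity $q(L'/L)$ is $h^1(F,\cO_F)$ for a smooth projective model $F$ over $L$. The letter $C$ denotes constants independent of $n$.

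\section{Heights and growth along fibrations}\label{sec-heights}

\subsection{Definition and basic properties}

Let $F$ be a normal projective model of a function field $L'/L$, with a fixed polarization. The \emph{height} $h_{L'/L}(a)$ of $a\in L'$ is the degree of its polar divisor. We write $h$ when the extension is clear.

\begin{lem}\label{lem-h}
\begin{enumerate}
\item Up to a bounded factor, $h(a)$ is unchanged if we change the polarized model, or replace $L'$ by a larger function field over $L$.
\item We have $h(1/a)=h(a)$, and $h(a+b),h(ab)\le h(a)+h(b)$. If $b^m+c_1b^{m-1}+\dots+c_m=0$, then $h(b)\le\sum h(c_i)$.
\item Fix generators $t_1,\dots,t_l$ of $L'/L$. Then $1+h(a)$ is comparable to the least $m\ge1$ such that $a$ is a quotient of polynomials of degree $\le m$ in the $t_i$, with coefficients in $L$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard. We have $h(a)=(\Phi\cdot H^{\dim F-1})$, where $H$ is the polarization and $\Phi$ is the nef class of a fiber of $a$ on a blow-up of $F$. On a common model, each of two nef and big classes is bounded by a multiple of the other. This gives (1) for a change of model and for finite extensions. For a purely transcendental extension, use $F\times\P^1$. Statement (2) follows by comparing poles.

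For (3), we may change the generators and assume that $F$ is projectively normal. An effective divisor of degree $m$ is contained in a hypersurface section of degree $m$, obtained by taking cones over its components. This gives one inequality, and the other is clear.
\end{proof}

Let $\gs$ be an automorphism of $L'$ with $\gs(L)=L$. We say that $L'/L$ has \emph{growth $O(n^r)$} if $h_{L'/L}(\gs^na)=O(n^r)$ for every $a\in L'$. For $L=\C$, we speak of the growth of $L'$.

The condition is unchanged when $\gs$ is replaced by a positive power. By Lemma~\ref{lem-h}(2), it suffices to check it on a transcendence basis. The field $K$ has growth $O(n^r)$ if and only if $\deg(f^n)=O(n^r)$. Likewise, the condition in Definition~\ref{def-tower} says that $\C(X_i)/\C(X_{i-1})$ has growth $O(n^{r_i})$.

\begin{lem}\label{lem-base}
Let $L'/L$ and $P'/P$ be $\gs$-stable function fields with $L\subset P$ and $L'\subset P'$. Assume that $P'$ is algebraic over $PL'$. If $L'/L$ has growth $O(n^r)$, then so does $P'/P$.
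\end{lem}

\begin{proof}
For $a\in L'$, write $\gs^na$ as a quotient of polynomials of degree $O(n^r)$ over $L$ in fixed generators. The same expression shows that $h_{P'/P}(\gs^na)=O(n^r)$. Finally, $L'$ contains a transcendence basis of $P'/P$.
\end{proof}

The next lemma is the familiar reason why $k(f)$ is even, applied to a single function.

\begin{lem}\label{lem-even}
Let $f\in\Aut(X)$ have zero entropy. If a $\gs$-stable subfield of $K$ has growth $O(n^\beta)$, then it has growth $O(n^{2\lfloor\beta/2\rfloor})$.
\end{lem}

\begin{proof}
We may assume that $f^*$ is unipotent on $H^{1,1}(X)$. If $D$ is the polar divisor of $a\in K$, then $h(\gs^na)=((f^n)^*D\cdot H^{d-1})$. This is a polynomial in $n$ which is nonnegative on all of $\Z$, so its degree is even.
\end{proof}

\subsection{Fibrations of irregularity zero}

\begin{pro}\label{pro-cost}
Let $L'/L$ be a $\gs$-stable function field with $q(L'/L)=0$, where $L$ is finitely generated over $\C$. If $L$ has growth $O(n^\beta)$ and $L'/L$ has growth $O(n^r)$, then $L'$ has growth $O(n^{\beta+r+1})$.
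\end{pro}

\begin{proof}
Let $F$ be a smooth projective model of $L'/L$, of dimension $m\ge1$. As $q=0$, the group $\Pic(F)$ embeds into the N\'eron--Severi group of $F_{\overline L}$. Choose a very ample effective divisor $D$ whose components generate $\Pic(F)$. Choose a finite morphism $F\to\P^m_L$ such that $D$ is the pullback of the hyperplane at infinity, and let $t=(t_1,\dots,t_m)$ be the affine coordinates. Fix $a\in L'\setminus L$ and put $a_n=\gs^na$.

\smallskip
\emph{Step 1: numerators and denominators.}
The polar divisor $Z_n$ of $a_n$ on $F$ is effective of degree $O(n^r)$, so its class has norm $O(n^r)$. Hence there is $q_n\in L'^*$ with $\operatorname{div}(q_n)=Z_n-B_n$, where $B_n$ is supported on $D$ and has coefficients $O(n^r)$. Put $p_n=a_nq_n$. Then
$$p_n,q_n\in H^0(F,M_nD)\quad\text{with } M_n=O(n^r).$$

The automorphism $\gs$ comes from a birational map between $F$ and its $\gs$-twist. So there is a finite set $\Sigma$ of prime divisors, containing the components of $D$, with the following property. For $E\notin\Sigma$, we have $\ord_E\circ\,\gs=\ord_{E'}$ for a prime divisor $E'\not\subset D$ of $F$. For such $E$,
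$$\ord_E\gs(q_n)=\max\{0,-\ord_{E'}a_n\}=\ord_Eq_{n+1}.$$
Thus $u_n=q_{n+1}/\gs(q_n)$ is a $\Sigma$-unit. By Lemma~\ref{lem-h}(1),(2), it satisfies $h_{L'/L}(u_n)=O(n^r)$.

Let $\theta_1,\dots,\theta_l$ be a basis of the lattice of $\Sigma$-units modulo $L^*$. Rescaling the $q_n$ successively by elements of $L^*$, we obtain
\begin{equation}\label{eq-rec}
(p_{n+1},q_{n+1})=u_n\cdot(\gs p_n,\gs q_n),\qquad
u_n=\prod_i\theta_i^{c_i(n)},\quad |c_i(n)|\le C(n+1)^r.
\end{equation}

\emph{Step 2: local estimates.}
Let $w$ be a discrete valuation of $L$, trivial on $\C$. For $b\in L'$, put $|b|_w=\max_ve^{-v(b)}$, where $v$ runs over the extensions to $L'$ of the Gauss valuation of $L(t)$ attached to $w$. This norm is ultrametric and submultiplicative. It does not increase under $\Tr=\Tr_{L'/L(t)}$.

Choose a basis $(\varepsilon_i)$ of $L'/L(t)$ made of functions regular off $D$, and let $(e_i)$ be the dual basis for the trace. Every $b\in H^0(F,MD)$ can be written as
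\begin{equation}\label{eq-exp}
b=\sum_iP_i(t)e_i,\qquad P_i=\Tr(b\varepsilon_i)\in L[t],\qquad
\deg P_i\le M+C,\qquad |P_i|_w\le|b|_w|\varepsilon_i|_w.
\end{equation}

Consider the finitely many elements $p_0$, $q_0$, $\theta_i^{\pm1}$, $\varepsilon_i$, $\gs e_i$ and $\gs t_j$. Their minimal polynomials over $L(t)$ provide a finite set $\mathcal A\subset L^*$ with the following property. Setting $\delta(w)=\sum_{\alpha\in\mathcal A}|w(\alpha)|$, we have $\log|b|_w\le C\delta(w)$ for each of these elements $b$ and every $w$. After adding $\gs(\mathcal A)$ to $\mathcal A$, we also have $\log|\varepsilon_i|_{w\circ\gs}\le C\delta(w)$.

Apply $\gs$ to \eqref{eq-exp}. Applying $\gs$ to the coefficients of $P_i$ gives a polynomial of $w$-norm $|P_i|_{w\circ\gs}$. Therefore
$$\log|\gs b|_w\le\log|b|_{w\circ\gs}+C(M+1)\delta(w)\qquad\text{for } b\in H^0(F,MD).$$
Put $\mu_n(w)=\log\max\{|p_n|_w,|q_n|_w\}$. By \eqref{eq-rec},
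$$\mu_{n+1}(w)\le\mu_n(w\circ\gs)+C(n+1)^r\delta(w),$$
and hence
\begin{equation}\label{eq-mu}
\mu_n(w)\le C(n+1)^r\sum_{j=0}^n\delta(w\circ\gs^j).
\end{equation}
All these constants are independent of $w$.

\smallskip
\emph{Step 3: summation.}
Let $w$ run over the prime divisors of a normal projective model $W$ of $L/\C$. Then
$$\sum_w\deg(w)\,\delta(w\circ\gs^j)=2\sum_{\alpha\in\mathcal A}h_{L/\C}(\gs^j\alpha)\le C(j+1)^\beta.$$
Expand $p_n=\sum P_ie_i$ and $q_n=\sum Q_ie_i$ as in \eqref{eq-exp}. By \eqref{eq-mu}, the poles of all the coefficients of the $P_i$ and $Q_i$ are bounded by one effective divisor on $W$, of degree $O(n^{\beta+r+1})$. These polynomials have degree $O(n^r)$ in $t$. As functions on $W\times\P^m$, they therefore have height $O(n^{\beta+r+1})$. Lemma~\ref{lem-h} gives the same bound for $a_n=\sum P_ie_i/\sum Q_ie_i$.
\end{proof}

\section{The Albanese variety over the field of first integrals}\label{sec-alb}

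In this section, $f\in\Bir(X)$ is any map of zero entropy. Fix an extension of $\gs$ to $\overline K$. A finite Galois extension $K'/K$ is \emph{admissible} if it is stable under a positive power of $\gs$. We replace $\gs$ by positive powers freely.

Let $K'/K$ be admissible, with group $G$. As $\gs$ normalizes $G$, we may assume that it commutes with $G$. Let $S\subset K'$ be the field of $\gs$-periodic elements. It is $G$-stable and algebraically closed in $K'$. It is finitely generated, so we may assume that $\gs$ fixes it pointwise. The minimal polynomial over $K$ of a periodic element has periodic coefficients, so $S$ is algebraic over $S\cap K$.

Let $A$ be the Albanese variety of $K'/S$. A nonzero multiple of the Albanese map, suitably translated, is defined over $S$. It gives a point $x\in A(K')$. By functoriality,
$$\gs(x)=Ux+s,\qquad U\in\Aut(A),\quad s\in A(S).$$

\begin{lem}\label{lem-alb}
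The point $x$ is generic over $S$. After replacing $\gs$ by a power and $x$ by a translate of a nonzero multiple, the following hold.
\begin{enumerate}
\item $U$ is unipotent.
\item $A_{K'}$ descends to an abelian variety $A_K$ over $K$, in such a way that $x$, $s$ and $U$ are defined over $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V\subset A$ be the closure of $x$, and let $A_1$ be the identity component of its stabilizer. The variety $V/A_1$ is of general type \cite[Theorem 10.9]{Ue}. The map $y\mapsto Uy+s$ induces an automorphism of $V/A_1$, which has finite order by \cite[Corollary 14.3]{Ue}. So the function field of $V/A_1$ lies in $S$, and $V/A_1$ is a point. The differences of points of $V$ generate $A$, hence $V=A$.

By Lemma~\ref{lem-h}(1),(3), the degrees of the iterates of $y\mapsto Uy+s$ on $A$ grow subexponentially. So the eigenvalues of $U$ have modulus at most one. Kronecker's theorem gives (1).

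For $\gamma\in G$, functoriality gives a unique isomorphism $\iota_\gamma\colon A^\gamma\to A$ over $S$ with $\iota_\gamma(\gamma x)-x\in A(S)$. By uniqueness, the $\iota_\gamma$ form a descent datum. It defines $A_K$. The corresponding action $\gamma*y=\iota_\gamma(\gamma y)$ on $A(K')$ commutes with $\gs$. Evaluating at the generic point $x$ shows that it commutes with $U$. Now replace $x$ by $\sum_\gamma\gamma*x$, which is a translate of $|G|x$. Then $x$ and $s=\gs(x)-Ux$ are $G$-invariant.
\end{proof}

\emph{From now on, we choose $K'$ such that $\dim A$ is maximal.} This is possible because $\dim A\le d$. Let $Y$ be the algebraic closure of $S(x)$ in $K'$. It is stable under $\gs$ and $G$. We put
$$d_Y=\trdeg_\C Y=\trdeg_\C S+\dim A.$$
The next argument is in the spirit of the descent results of Chatzidakis--Hrushovski \cite{CH}.

\begin{pro}\label{pro-q}
Let $L'/L$ be a $\gs$-stable function field with $Y\subset L\subset L'\subset K'$. Then $q(L'/L)=0$.
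\end{pro}

\begin{proof}
Let $J$ be the Albanese variety of $L'/L$. Let $y\in J(L')$ be given by a nonzero multiple of the Albanese map, up to translation. We have $J^\gs\simeq J$ over $L$, so $L_1=L(J[3])$ is $\gs$-stable.

Choose a polarization of $J$ and a level $3$ structure over $L_1$. They define an $L_1$-point $\mu$ of a fine moduli space. Each point $\gs^n(\mu)$ corresponds to the same abelian variety $J$, with a polarization of the same degree. By Narasimhan--Nori \cite{NN}, there are only finitely many such polarizations up to isomorphism. So $\mu$ is periodic.

Let $K''$ be the Galois closure of $K'L_1$ over $K$. It is admissible; let $S''$, $A''$, $x''$ be the associated objects. Since $\mu$ is periodic, $J_{K''}$ is defined over $S''$. By the universal property of $A''$, both $x$ and $y$ are algebraic over $S''(x'')$.

Now $S''$ is algebraic over $S$, and $\dim A''\le\dim A$. So $S''(x'')$ is algebraic over $S(x)$. Hence $y$ is algebraic over $L$. This means that the Albanese map of $L'/L$ is constant, so $J=0$.
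\end{proof}

It remains to describe the growth of $Y$. If $A=0$, put $e=0$. Otherwise put $N=U-1$, and let $k\ge1$ satisfy $N^{k-1}\ne0=N^k$. Set
$$B=N^{k-1}A_K,\qquad g=\dim B,\qquad y=N^{k-1}s\in B(K).$$
After base change to $K'$, the pair $(B,y)$ is defined over $S$. Let $\hat h$ be the N\'eron--Tate height on $A(K')$ attached to a symmetric very ample line bundle and to the function field $K'/\C$. It is a positive semidefinite quadratic form, and it differs from the Weil height by a bounded function \cite[Chapter 5]{La}. Put
$$e=\begin{cases}k&\text{if }\hat h(y)>0,\\ k-1&\text{if }\hat h(y)=0.\end{cases}$$

\begin{pro}\label{pro-Y}
The field $Y$ has growth $O(n^{2e})$. If $A\neq0$, there are $x_1,\dots,x_k\in B(K)$ such that $(x_1,\dots,x_k)$ is a generic point of $B^k$ over $S$. These points are independent, and $\dim A\ge kg$.
\end{pro}

\begin{proof}
We may assume that $A\ne0$. We have
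$$\gs^nx=x+\sum_{j=1}^k\binom nj\big(N^jx+N^{j-1}s\big),$$
and the term $j=k$ equals $\binom nk y$. So $\hat h(\gs^nx)=O(n^{2e})$. This proves the first assertion, since $\gs$ fixes $S$.

By Poincar\'e reducibility, there is a homomorphism $\pi\colon A_K\to B$ over $K$ which restricts to an isogeny of $B$. It is defined over $S$ after base change to $K'$, by rigidity of homomorphisms. Put $x_i=\pi(N^{i-1}x)$. We must show that $(\pi N^{i-1})_i\colon A\to B^k$ is surjective.

Let $V\subset\operatorname{Lie}A$ be a subspace mapped isomorphically onto $\operatorname{Lie}B$ by $N^{k-1}$. On $N^jV$, the map $\pi N^{i-1}$ is an isomorphism onto $\operatorname{Lie}B$ if $i+j=k$, and is zero if $i+j>k$. So the differential is block triangular with invertible diagonal blocks on $\bigoplus_{j<k}N^jV$, and it is surjective.
\end{proof}

\section{Fiber powers of abelian varieties: Proof of Theorem~\ref{thm-power}}\label{sec-power}

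\subsection{An extension criterion}

We use the notation of Theorem~\ref{thm-power}. Fix a polarization of $B$ over $K$, and let $K_1=K(B[3])$, with Galois group $\Gamma$.

We choose a $\Gamma$-stable subfield $M_1\subset K_1$ with algebraic closure $M$, to which $B_{K_1}$ descends $\Gamma$-equivariantly together with its level $3$ structure. In cases (1)--(3), it is the field generated by the moduli point of $B$ with this level structure. In case (4), $B$ comes from a subfield $K_0\subset K$ of transcendence degree one, and we take $M_1=K_0(B[3])$.

Let $V$ be a $\Gamma$-equivariant smooth projective model of $M_1$. We may assume that the classifying map extends to a morphism from $V$ to the Satake compactification, and that the preimage $\partial$ of the boundary is a simple normal crossing divisor. The level structure forces semistable reduction. So the abelian scheme over $V\setminus\partial$ extends uniquely to a semiabelian scheme $\cG\to V$ \cite[Theorem V.6.7]{FC}, on which $\Gamma$ acts. Let $\lambda$ be its Hodge line bundle.

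For a valuation $v$ of $K_1$ and a section $\varphi$ of a line bundle on $V$, we compute $v(\varphi)$ in a local frame at the center of $v$.

\begin{lem}\label{lem-crit}
Assume that $k\ge6$. Let $\varphi$ be a nonzero section of $\big(\omega_V(\partial)\otimes\lambda^{k}\big)^{\otimes m}$, with $m\ge1$, satisfying the following condition.
\begin{itemize}
\item[$(*)$] If $B$ has bad semistable reduction along a prime divisor $D\subset X$, and $v$ is a valuation of $K_1$ with $v|_K=\ord_D$, then $v(\varphi)\ge m$.
\end{itemize}
Then $z(X)\ge p$, where $p=kg+\dim V$.
\end{lem}

\begin{proof}
Replacing $\varphi$ by the product of its translates, we may assume that it is $\Gamma$-invariant. It defines an $m$-canonical form on the fiber power $\cG^k$, with logarithmic poles over $\partial$. Let $X_1$ be the normalization of $X$ in $K_1$. The points $x_i$ define a $\Gamma$-equivariant rational map $\psi\colon X_1\dto\cG^k$, which is dominant by independence. Pulling back and descending, we obtain a nonzero rational section $\Phi$ of $(\Omega_X^p)^{\otimes m}$.

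We claim that $\Phi$ is regular along every prime divisor $D\subset X$. Let $D_1\subset X_1$ lie over $D$, with ramification index $\nu$. Multiplying the $x_i$ by a positive integer only multiplies $\Phi$ by a constant. Over the local ring of $D_1$, the pullback of $\cG$ is the identity component of the N\'eron model. So we may assume that $\psi$ is a morphism at the generic point of $D_1$.

Let $o$ be the order of the pullback of $\Phi$ along $D_1$, as a section of $\Omega^p_{X_1}(\log D_1)^{\otimes m}$. Then $\Phi$ has order $o/\nu$ as a section of $\Omega_X^p(\log D)^{\otimes m}$. Hence $\Phi$ is regular along $D$ as soon as $o\ge m\nu$. There are three cases.

\smallskip
\emph{Good reduction.} Here $\nu=1$, and the generic point of $D_1$ lies over $V\setminus\partial$. So $\Phi$ is regular along $D$.

\smallskip
\emph{Bad semistable reduction.} Logarithmic forms pull back to logarithmic forms. So $o\ge\nu\,v(\varphi)\ge m\nu$ by $(*)$.

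\smallskip
\emph{Non-semistable reduction.} We adapt the Reid--Tai argument. Let $P\in D_1$ be general, and put $\zeta=e^{2\pi i/\nu}$. Let $\gamma$ be the generator of the inertia group which multiplies a local equation $\tau$ of $D_1$ by $\zeta$. Then $\gamma$ fixes $\psi(P)=(Q_1,\dots,Q_k)$. It acts by a group automorphism on the fiber $\cG_0$ of $\cG$ containing the $Q_i$.

This automorphism is nontrivial. Otherwise the monodromy of $B$ around $D$ would be trivial on the subspace $H_1(\cG_0,\Q)$. It would also be trivial on the quotient, which is dual to the homology of the toric part of $\cG_0$. The monodromy would then be unipotent, and $B$ semistable along $D$.

Let $\zeta^{a_1},\dots,\zeta^{a_g}$, with $0\le a_j<\nu$, be the eigenvalues of $\gamma$ on the cotangent space of $\cG_0$ at the origin. The action on $H_1(\cG_0,\Q)$ is rational and nontrivial. So there is $l\ge2$ such that, for every primitive $l$-th root of unity $\xi$, one of $\xi,\bar\xi$ is among the $\zeta^{a_j}$. There is an integer prime to $l$ in $[l/6,l/2]$. Indeed, take $1$ if $l=2$, and otherwise take $(l-1)/2$, $l/2-1$ or $l/2-2$ according as $l$ is odd, $0$ or $2$ modulo $4$. Therefore
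$$\sum_ja_j\ge\nu/6.$$

Translation by $Q_i$ commutes with $\gamma$. So we can choose relative local coordinates $z_{i1},\dots,z_{ig}$ for $\cG\to V$ at $Q_i$ with $\gamma^*z_{ij}=\zeta^{a_j}z_{ij}$. Then $\psi^*z_{ij}$ is divisible by $\tau^{a_j}$, and so
$$\psi^*dz_{ij}\in\tau^{a_j}\,\Omega^1_{X_1}(\log D_1).$$
Near $\psi(P)$, our form is a regular multiple of $\big(\eta\wedge\bigwedge_{i,j}dz_{ij}\big)^{\otimes m}$, where $\eta$ is a logarithmic form on $V$. Hence $o\ge mk\sum_ja_j\ge m\nu$. This proves the claim.

\smallskip
Finally, consider a very free rational curve in a general fiber of the MRC fibration \cite[IV.3, IV.5]{Ko}. On this curve, $\Omega_X^1$ is a sum of $z$ trivial line bundles and $d-z$ negative ones. If $p>z$, then $\Phi$ vanishes on every such curve, which is impossible.
\end{proof}

\subsection{Construction of the sections}

\begin{proof}[Proof of Theorem~\ref{thm-power}]
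In each case we exhibit a section $\varphi$ as in Lemma~\ref{lem-crit}.

\smallskip
\emph{Case (2).} Here $V$ is a point and $(*)$ is vacuous.

\smallskip
\emph{Case (3).} By (2), we may assume that $V$ is the modular curve of level $3$. Then $\omega_V(\partial)\simeq\lambda^2$. Let $\Delta\in H^0(V,\lambda^{12})$ be the discriminant, and take $\varphi=\Delta^{k+2}$ and $m=12$. For $v$ as in $(*)$, we have $v(\Delta)=-\ord_Dj(B)\ge1$. So $v(\varphi)\ge k+2\ge12$.

\smallskip
\emph{Case (4).} Let $T$ be the smooth projective curve with function field $K_0$, and let $\pi\colon V\to T$ be the projection. Let $T_\infty$ be the reduced polar divisor of the $j$-invariant. Over $P\notin T_\infty$, the ramification index of $\pi$ is $\nu_P=12/\gcd(12,\ord_P\Delta)$, where $\Delta$ is the discriminant of a Weierstrass equation over $K_0$. Put
$$\Theta=K_T+\sum_{P\notin T_\infty}\Big(1-\frac1{\nu_P}\Big)P+\frac k{12}\,j^*(\infty).$$
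Then $K_V+\partial+k\lambda\sim_\Q\pi^*(\Theta+T_\infty)$. If $\Theta$ is $\Q$-linearly equivalent to an effective divisor, we get a section $\varphi$ vanishing along $m\pi^*T_\infty$. It satisfies $(*)$, because $v$ takes integer values on $K_0$.

This effectivity is clear if $T$ has positive genus. If $T=\P^1$, we must check that $\deg\Theta\ge0$. Recall that $j=c_4^3/\Delta$ and $j-1728=c_6^2/\Delta$. So $3\mid\nu_P$ at a zero of $j$ of order $1$ or $2$, and $4\mid\nu_P$ at a simple zero of $j-1728$. As $k\ge8$, we find
$$\deg\Theta+2\ \ge\
\begin{cases}
\frac23+\frac34+\frac23&\text{if }\deg j=1,\\[2pt]
\frac23+\frac43&\text{if }\deg j=2,\\[2pt]
2&\text{if }\deg j\ge3.
\end{cases}$$
In all three cases, $\deg\Theta\ge0$.

\smallskip
\emph{Case (1).} The period map of $V\setminus\partial$ is generically immersive, so $\omega_V(\partial)$ is big \cite{Zu,BrC}. It suffices to find, for sufficiently divisible $m$, a nonzero section $F$ of $\lambda^{km}$ with $v(F)\ge m$ for all $v$ as in $(*)$.

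By Zarhin's trick \cite{Za}, the polarization of $B$ induces a principal polarization on $\widetilde B=(B\times B^\vee)^4$, compatibly over $K$ and over $M_1$. The Hodge line bundle of $\widetilde B$ on $V$ is $\lambda^8$, since isogenies are \'etale.

Shepherd-Barron \cite[Theorem 0.1]{SB} proved the following. On the perfect cone compactification of the moduli space of principally polarized abelian varieties, $a$ times the Hodge class minus the boundary is ample for every $a>12$. We apply this in dimension $8g$, with $a=k/8>12$. For sufficiently divisible $m$, it gives a Siegel modular form
$$F(\tau)=\sum_Rc(R)\,e^{2\pi i\operatorname{tr}(R\tau)}$$
of level one and weight $km/8$, which vanishes to order at least $m$ along the boundary and does not vanish on the image of $V$. The vanishing condition means that $c(R)=0$ unless ${}^tuRu\ge m$ for all nonzero integer vectors $u$. The form $F$ defines a nonzero section of $\lambda^{km}$.

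Let $D$ and $v$ be as in $(*)$. Take a disc with coordinate $t$, transverse to $D$ at a general point. As $\widetilde B$ is semistable along $D$, its period matrix on this disc has the form
$$\tau(t)=\frac{\log t}{2\pi i}\,Q+(\text{holomorphic}),$$
where $Q\ne0$ is an \emph{integral} positive semidefinite matrix. So $v(F)$ is at least the minimum of $\operatorname{tr}(RQ)$ over those $R$ with $c(R)\ne0$.

That this minimum is at least $m$ is an inequality of Barnes--Cohn \cite{BC}; here is a proof. Let $\rho$ be the rank of $Q$. Write $Q=PQ'\,{}^tP$, with $P$ integral and $Q'$ integral positive definite of size $\rho$. The form $R'={}^tPRP$ has minimum at least $m$, so $(\det R')^{1/\rho}\ge m/\rho$ by Minkowski's theorem. Since $\det Q'\ge1$,
$$\operatorname{tr}(RQ)=\operatorname{tr}(R'Q')\ge\rho\,(\det R'\det Q')^{1/\rho}\ge m.\qedhere$$
\end{proof}

\section{Upper bounds: Proofs of Theorem~\ref{thm-aut} and Theorem~\ref{thm-bir}(1)}\label{sec-upper}

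We return to the notation of Section~\ref{sec-alb}.

\begin{pro}\label{pro-e}
We have $2e\le\max\{192,\,2z-2\}$ and $2e-d_Y\le\max\{6,\,z-2\}$.
\end{pro}

\begin{proof}
We may assume that $A\ne0$. Suppose first that $g\ge2$. Then $d_Y\ge2k\ge2e$. Moreover, either $e\le k\le96$, or $z\ge2k\ge e+1$ by Theorem~\ref{thm-power}(1). Both inequalities follow.

Now let $g=1$, and put $\epsilon=\trdeg_\C\C(j(B))\in\{0,1\}$. Note that $j(B)\in S$. We claim that one of the following holds.
\begin{itemize}
\item[(a)] $B(K)$ contains $e+1$ independent points, and $d_Y\ge e+1+\epsilon$.
\item[(b)] $e=k$, $d_Y\ge e+1$, and $B$ is the base change of a non-isotrivial elliptic curve over a subfield of $K$ of transcendence degree one.
\end{itemize}

If $e=k-1$, then (a) holds by Proposition~\ref{pro-Y}. If $e=k$, then $y$ is not torsion. So $(B,y)$ has a unique Tate normal form
$$v^2+(1-c)uv-bv=u^3-bu^2,\qquad y=(0,0).$$
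By uniqueness, $b$ and $c$ lie in $K\cap S$. They are not both constant, because $\hat h(y)>0$. If $\trdeg_\C\C(b,c)=\epsilon+1$, then $y,x_1,\dots,x_k$ are independent and $d_Y\ge\epsilon+1+k$, which is (a). Otherwise $\trdeg_\C\C(b,c)=\epsilon=1$, which gives (b). This proves the claim.

In case (a), we have $2e-d_Y\le e-1-\epsilon$. If $\epsilon=0$ and $e\le4$, or if $\epsilon=1$ and $e\le8$, this is at most $6$. Otherwise $z\ge e+1$ by Theorem~\ref{thm-power}(2),(3).

In case (b), we have $2e-d_Y\le e-1$. If $e\le7$, this is at most $6$. Otherwise $z\ge e+1$ by Theorem~\ref{thm-power}(4).

Thus either $e\le8$ and $2e-d_Y\le6$, or $2e\le2z-2$ and $2e-d_Y\le e-1\le z-2$.
\end{proof}

Theorem~\ref{thm-aut} and Theorem~\ref{thm-bir}(1) are the case $r=0$ of the following result.

\begin{thm}\label{thm-general}
Suppose that $f\in\Bir(X)$ has a tower of type $(r_1,\dots,r_s)$, and put $r=\sum r_i$. Then
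$$\deg(f^n)=O\big(n^{d+r+\max\{6,\,z-2\}}\big).$$
If $f\in\Aut(X)$, then $k(f)\le\max\{192,\,2z-2\}+2r$.
\end{thm}

\begin{proof}
Let $L_i$ be the algebraic closure of $Y\cdot\C(X_i)$ in $K'$. This gives a chain
$$Y=L_0\subset L_1\subset\dots\subset L_s=K'$$
of fields stable under $\gs$ and $G$. At most $d-d_Y$ of the inclusions are strict. By Lemma~\ref{lem-base}, the extension $L_i/L_{i-1}$ has growth $O(n^{r_i})$. By Proposition~\ref{pro-q}, it has irregularity zero.

The field $L_0$ has growth $O(n^{2e})$ by Proposition~\ref{pro-Y}. By Proposition~\ref{pro-cost}, each strict inclusion raises the exponent by at most $r_i+1$. Hence
$$\deg(f^n)=O\big(n^{2e+d-d_Y+r}\big),$$
and Proposition~\ref{pro-e} gives the first assertion.

Assume now that $f$ is an automorphism. Each $L_i$ is finite over $L_i^G\subset K$, so the conclusion of Lemma~\ref{lem-even} holds for $L_i$. At every step we may therefore round the exponent down to an even integer. It then increases by at most $2\lfloor(r_i+1)/2\rfloor\le2r_i$. So $k(f)\le2e+2r$, and we conclude by Proposition~\ref{pro-e}.
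\end{proof}

\section{Some explicit examples: Proof of Theorem~\ref{thm-bir}(2)}\label{sec-ex}

\begin{example}\label{ex-M110}
Let $M_{1,10}$ be the moduli space of tuples $(E;x_1,\dots,x_9)$, where $E$ is an elliptic curve and the $x_i$ are distinct nonzero points of $E$. It has dimension $10$, and it is rational by Belorousski \cite{Be}. Define a birational self-map by
$$f_0(E;x_1,\dots,x_9)=(E;\,x_1,\,x_2+x_1,\,\dots,\,x_9+x_8).$$
The forgetful maps $M_{1,10}\to M_{1,9}\to\dots\to M_{1,1}$ form an equivariant tower of curve fibrations. So $f_0$ is integrable.

Let $\mathcal E$ be the universal curve over $\C(M_{1,10})$. The Weber function of $x_9$ is the abscissa of $x_9$, normalized so as to be invariant under isomorphisms. It is a rational function $\xi$ on $M_{1,10}$, and $\xi\circ f_0^n$ is the Weber function of
$$\sum_{j=0}^8\binom nj x_{9-j}.$$
Its height equals a fixed positive multiple of the N\'eron--Tate height of this point of $\mathcal E$, up to a bounded error. The point $x_1$ is not torsion and $\mathcal E$ is not isotrivial, so $\hat h(x_1)>0$. Hence $\deg(f_0^n)\ge cn^{16}$ for some $c>0$.
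\end{example}

To raise the dimension, we use skew products of the kind considered by Urech \cite{Ur} and D\'eserti \cite{De}.

\begin{lem}\label{lem-skew}
Let $f_0\in\Bir(W)$ be integrable, with $\deg(f_0^n)\ge cn^\beta$ for some $c>0$. For every $u\ge1$, there are an integrable $f\in\Bir(W\times\P^u)$ and $c'>0$ with $\deg(f^n)\ge c'n^{\beta+u}$.
\end{lem}

\begin{proof}
Let $a=\ell/\ell'$ be the ratio of two very general linear forms on $W$. Put
$$f(b,w_1,\dots,w_u)=\big(f_0(b),\ a(b)w_1,\ w_1w_2,\ \dots,\ w_{u-1}w_u\big).$$
This map is integrable. Up to a monomial in the $w_i$, the function $w_u\circ f^n$ equals
$$\prod_{j=0}^{n-1}(a\circ f_0^j)^{\binom{n-1-j}{u-1}}.$$

We have $\operatorname{div}(a\circ f_0^j)=D_j-D_j'$, where $D_j$ and $D_j'$ are the members given by $\ell$ and $\ell'$ of the mobile linear system defining $f_0^j$. They have degree $\deg(f_0^j)$. As $\ell'$ is very general, no $D_i'$ shares a component with any $D_j$. Hence $h(w_u\circ f^n)$ is at least a constant times
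$$\sum_{j=0}^{n-1}\binom{n-1-j}{u-1}\deg(f_0^j),$$
and this sum is at least a constant times $n^{\beta+u}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bir}(2)]
For $d\ge10$, Example~\ref{ex-M110} and Lemma~\ref{lem-skew} give an integrable map of the rational variety $M_{1,10}\times\P^{d-10}$ whose degrees are at least of order $n^{d+6}$.

For $d\ge z\ge8$, start instead from a single unipotent Jordan block acting on $E^z$, whose degrees have order $n^{2z-2}$ \cite[\S4.1]{DLOZ}. We obtain an integrable map of $E^z\times\P^{d-z}$ whose degrees are at least of order $n^{d+z-2}$.

In both cases, Theorem~\ref{thm-bir}(1) gives the matching upper bound.
\end{proof}

\end{document}
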